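\documentclass[reqno,10pt]{article}

\usepackage{amsmath,amsthm,amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\res}{\mathop{\hbox{\vrule height 7pt width .5pt depth 0pt
\vrule height .5pt width 6pt depth 0pt}}\nolimits}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Mmn}{{\mathbb M}^{m{\times}n}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\C}{{\mathcal C}}
\newcommand{\G}{{\mathcal G}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\let\O=\Omega

\begin{document}

\begin{center}
{\Large Lower semicontinuity of surface energies:\\[1mm] failure of convexification and undecidability}\\[5mm]
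Claude. Autonomous unpublished manuscript\\[5mm]
\begin{minipage}[c]{0.8\textwidth}
{\small \textbf{Abstract.}
We study anisotropic surface energies on piecewise constant functions. When the density is one-homogeneous in the jump, lower semicontinuity is a convexity condition. Ambrosio and Braides conjectured in 1990 that the same holds for partitions into finitely many phases. We disprove this conjecture in every dimension $n\ge2$ with four phases, the least possible number. We then show that no effective criterion can take its place: for a fixed number of phases and crystalline surface tensions with rational coefficients, lower semicontinuity is algorithmically undecidable, already in the plane. The same is true for continuous densities with linear growth which depend only on the jump and the normal. The proofs use nonlinear calibrations, which are functions of the thicknesses of the phases along parallel lines.}
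\end{minipage}
\end{center}

\section{Introduction}

Energies carried by the discontinuities of a piecewise constant function appear in models of immiscible fluids, polycrystals, image segmentation, fracture and dislocations. A basic example is
\begin{equation}\label{eq:F}
F_g(u;\O)=\int_{J_u\cap\O} g([u],\nu_u)\,d\HH^{n-1},
\end{equation}
where $u:\O\subset\R^n\to\R^m$ jumps by $[u]$ across the set $J_u$ with normal $\nu_u$. Suppose that $u$ equals the $i$-th vector $e_i$ of the canonical basis on a set $E_i$, and that the $\varphi_{ij}:=g(e_j-e_i,\cdot)$ are norms. Then \eqref{eq:F} is the energy
\begin{equation}\label{eq:part}
\sum_{i<j}\int_{\partial^*E_i\cap\partial^*E_j\cap\O}\varphi_{ij}(\nu)\,d\HH^{n-1}
\end{equation}
of a partition into $m$ phases. The first thing one needs to know about such a functional is whether it is lower semicontinuous in $L^1$.

By a theorem of Ambrosio and Braides \cite{AB}, this happens exactly when all flat interfaces are minimizers, a property called $BV$-ellipticity. Like Morrey's quasiconvexity, it involves all competitors, and one would like to replace it by a condition that can be read off the density. For isotropic tensions $\varphi_{ij}=c_{ij}|\cdot|$, and for three phases, the triangle inequalities are such a condition, but they are not sufficient in general (see \cite{AB,White,Morgan,Caraballo}).

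A natural candidate comes from convexification. Babadjian and Iurlano \cite{BI} showed that the relaxation of $\int_{J_u}|[u]|\,d\HH^{n-1}$ from piecewise constant functions is the total variation associated with the Schatten-$1$ norm. This norm is the largest convex function lying below the Frobenius norm on rank-one matrices. The reason is that every decomposition of a matrix into rank-one terms can be realized by superposing laminates. More generally, for densities which are positively one-homogeneous in the jump, $BV$-ellipticity is equivalent to {\it biconvexity}, that is, to the representation
\begin{equation}\label{eq:biconvex}
g(z,\nu)=\Phi(z\otimes\nu),\qquad \Phi\text{ convex and positively one-homogeneous},
\end{equation}
see \cite{Silhavy,EKM}. For partitions, \eqref{eq:biconvex} is the same as the joint convexity of \cite[Section 5.3]{AFP}, and it means that every flat interface has a paired calibration in the sense of \cite{LM}. It is sufficient for lower semicontinuity, and Ambrosio and Braides \cite{AB} conjectured that it is also necessary. To our knowledge this conjecture has remained open; see the discussion in \cite{EKM}.

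\medskip

Our first aim is to disprove it. In every dimension $n\ge2$ we construct a lower semicontinuous energy \eqref{eq:part} with four phases which is not biconvex (Theorem \ref{thm:four}). The norms can be taken crystalline, or smooth and uniformly convex.

\medskip

Our second aim is to show that the conjecture cannot be repaired. For $m\ge2018$ phases, no algorithm decides whether a given energy \eqref{eq:part}, with rational crystalline norms, is lower semicontinuous (Theorem \ref{thm:part}). The same holds for energies \eqref{eq:F} on $\R^m$-valued functions, with a continuous density comparable to $|z||\nu|$ (Theorem \ref{thm:jump}). Thus a problem which reduces to convexity for homogeneous densities becomes undecidable once homogeneity is dropped. For bulk energies, quasiconvexity is known to differ from rank-one convexity \cite{Sverak} and to be nonlocal \cite{Kristensen}. We know of no earlier undecidability result for either kind of energy.

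\medskip

Both theorems rest on one observation. In the plane, a flat interface may be replaced by a thin stack of layers. If only certain slopes are cheap, the thicknesses of the layers evolve, as functions of $x_1$, with velocities determined by the phases met on the vertical line. The rank-one decompositions behind \eqref{eq:biconvex} only record the averages of these velocities, whereas an actual competitor has to follow a trajectory. Accordingly, we replace classical calibrations, which are linear in the thicknesses, by nonlinear functions of them (Proposition \ref{prop:cal}). With two layers, this detects an average motion that no trajectory realizes. With more layers, the trajectories compute products of matrices, and can be made to search for a solution of Post's correspondence problem. The passage from Post's problem to matrix products is classical in the theory of probabilistic automata \cite{Paz,BC}. The use of dynamics in an orthant as a computer has a precedent in Gamarnik's work on queueing systems \cite{Gamarnik}.

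\section{Notation}\label{sec:notation}

\subsection{Matrices and cones}

We denote by $\Mmn$ the space of real $m\times n$ matrices, by $X^k$ the $k$-th column of $X$, and we set $a\otimes b=ab^T$. The Euclidean norm is $|\cdot|$, and $|\cdot|_1$ is the sum of the absolute values of the entries. All distances to sets are taken with respect to $|\cdot|_1$. Inequalities between vectors, and the positive and negative parts $y^\pm$ of a vector, are understood componentwise.

A real-valued function is {\it sublinear} if it is convex and positively one-homogeneous. A norm is {\it rational crystalline} if it is the maximum of finitely many linear forms with rational coefficients. An algorithm receives such a norm as the list of these forms.

The distance to a convex cone is sublinear. If the cone has finitely many rational generators, then by linear programming duality this distance is the maximum of finitely many rational linear forms, which can be computed from the generators. We shall use Hoffman's estimate \cite{Hoffman}.

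\begin{lem}\label{lem:hoffman}
For every matrix $P$ there is a constant $C$ such that
$$\dist(x,\{y:Py\le c\})\le C\,|(Px-c)^+|_1$$
for all $x$ and all $c$ for which the set $\{y:Py\le c\}$ is not empty.
\end{lem}

We also recall the decomposition of flows in a finite directed graph without directed cycles. If nonnegative weights $t_{ij}$ on the arcs satisfy $\sum t_{ij}(e_j-e_i)=e_{p'}-e_p$ with $p\ne p'$, then $t$ is a convex combination of directed paths from $p$ to $p'$.

\subsection{Functional spaces and surface energies}

We follow \cite{AFP} for functions of bounded variation. Throughout, $n\ge2$ and $\O\subset\R^n$ is a nonempty bounded open set. For $Z\subset\R^m$, let $PC(\O;Z)$ be the set of all $u\in BV(\O;\R^m)$ which take finitely many values, all in $Z$. For such functions
$$Du=[u]\otimes\nu_u\,\HH^{n-1}\res J_u .$$
We index the coordinates of $\R^m$ by a set $T$ of $m$ {\it phases} and put $Z_T:=\{e_i:i\in T\}$. Thus $PC(\O;Z_T)$ is the space of partitions of $\O$ into $m$ sets of finite perimeter.

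A {\it density} on $Z$ is a function $g:(Z-Z)\times\R^n\to\R$, continuous and positively one-homogeneous in the second variable, with $g(0,\cdot)=0$ and $g(-z,-\nu)=g(z,\nu)$. A family of norms $\varphi_{ij}=\varphi_{ji}$ is identified with the density $g(e_j-e_i,\nu)=\varphi_{ij}(\nu)$ on $Z_T$. A {\it flat interface} is a function taking two distinct constant values on the two sides of a hyperplane.

\begin{defn}
A density $g$ is {\it $BV$-elliptic} on $Z$ if $F_g(u;U)\ge F_g(u_0;U)$ whenever $U$ is a bounded open set, $u_0$ is a flat interface with values in $Z$, $u\in PC(U;Z)$ and $\{u\ne u_0\}\Subset U$. It is {\it biconvex} on $Z$ if \eqref{eq:biconvex} holds for all $z\in Z-Z$ and $\nu\in\R^n$, with a sublinear function $\Phi$ on $\Mmn$.
\end{defn}

Enlarging $U$ adds the same amount to both energies, so one may take $U$ to be a cube. Since $Du(U)=Du_0(U)$, biconvex densities are $BV$-elliptic by Jensen's inequality, and equality holds if $\Phi$ is linear. Sums, averages and maxima of $BV$-elliptic densities are $BV$-elliptic. So is $g(z,R\nu)$, if $g$ is $BV$-elliptic and $R$ is orthogonal. The following result is due to Ambrosio and Braides \cite{AB}, see also \cite[Theorem 5.14]{AFP}.

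\begin{thm}\label{thm:AB}
Let $Z$ be finite, and let $g$ be a density on $Z$ such that $g(z,\cdot)$ is a norm for $z\ne0$. Then $F_g(\cdot;\O)$ is lower semicontinuous on $PC(\O;Z)$ with respect to $L^1$ convergence if and only if $g$ is $BV$-elliptic on $Z$.
\end{thm}

It will be enough to work in the plane.

\begin{lem}\label{lem:dim}
Let $g\ge0$ be a density on $Z$ in dimension two. For $n\ge3$ and $\nu=(\nu',\nu'')\in\R^2\times\R^{n-2}$, set
$$g^{(n)}(z,\nu):=g(z,\nu')+|z|_1|\nu''|_1 .$$
Then $g^{(n)}$ is $BV$-elliptic on $Z$ if and only if $g$ is.
\end{lem}

\begin{proof}
Let $g$ be $BV$-elliptic. The term $|z|_1|\nu''|_1$ is biconvex. By slicing, the energy of $u$ for the density $g(z,\nu')$ is the integral over $x''$ of the planar energies $F_g(u(\cdot,x''))$. If $u$ is a compact perturbation of a flat interface $u_0$, then almost every $u(\cdot,x'')$ is a compact perturbation of $u_0(\cdot,x'')$, which is flat or constant. Hence $g^{(n)}$ is $BV$-elliptic.

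Conversely, let a planar $u$ have less energy than $u_0$ in $U$. Take the function equal to $u(x')$ in $U\times(-R,R)^{n-2}$ and to $u_0(x')$ elsewhere. It gains at least $cR^{n-2}$ and loses at most $CR^{n-3}$, so it has less energy than $u_0(x')$ for large $R$.
\end{proof}

\section{Nonlinear calibration of flat interfaces}\label{sec:cal}

In this section $n=2$, and $Z$ is either $Z_T$ or $\Z^m$. We distinguish a bottom phase $\bot$ and a top phase $\top$, and we set
$$I:=T\setminus\{\bot,\top\},\qquad z_0:=e_\top-e_\bot .$$
For $\xi\in\R^m$, we denote by $\xi_\bot$ its $\bot$-coordinate and by $\xi_I\in\R^I$ the vector of its $I$-coordinates. An interface with slope $\sigma$, across which $u$ jumps upwards by $z$, contributes $z\otimes(-\sigma,1)$ to $Du$ per unit of horizontal length.

We first build a density which favours a prescribed list of interfaces.

\begin{defn}\label{def:g}
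Let $\G\subset\mathbb M^{m\times2}$ be a finite set of rational matrices on which some linear form is strictly positive. Let $\C$ be the convex cone generated by $\G$, and $\Delta(X):=\dist(X,\C)$. Given an integer $M\ge1$, fix a rational linear form $\ell$ with $2\ell(G)\ge M|G|_1$ for all $G\in\G$. For $z\in\Z^m$ and $\nu\in\R^2$, set
$$\psi(z,\nu):=M\Delta(z\otimes\nu)\qquad\text{if }z\ne\pm z_0,$$
$$\psi(z_0,\nu)=\psi(-z_0,-\nu):=\max\{M\Delta(z_0\otimes\nu),-\nu_1\}.$$
The {\it density associated with $\G$ and $M$} is
$$g(z,\nu):=\max\{\psi(z,\nu)+\ell(z\otimes\nu),\ \psi(z,-\nu)-\ell(z\otimes\nu)\}.$$
\end{defn}

\begin{lem}\label{lem:g}
There are rational crystalline norms $\|\cdot\|$ on $\mathbb M^{m\times2}$ and $\phi$ on $\R^2$, computable from $\G$ and $M$, such that $g(z,\nu)=\|z\otimes\nu\|$ for $z\ne\pm z_0$ and $g(\pm z_0,\cdot)=\phi$. Moreover,
\begin{align}
g(z,\nu)&=\ell(z\otimes\nu)&&\text{if }z\ne\pm z_0\text{ and }z\otimes\nu\in\C,\label{eq:cheap}\\
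g(z_0,\nu)&\ge\ell(z_0\otimes\nu)-\nu_1&&\text{for all }\nu.\label{eq:bump}
\end{align}
\end{lem}

\begin{proof}
The form $\ell$ can be found by linear programming. By subadditivity, $2\ell(X)\ge M|X|_1\ge M\Delta(-X)$ for all $X\in\C$. This gives \eqref{eq:cheap}, and also $\C\cap(-\C)=\{0\}$. The function
$$\|X\|:=\max\{M\Delta(X)+\ell(X),\,M\Delta(-X)-\ell(X)\}$$
is even and sublinear. It is at least $\frac M2(\Delta(X)+\Delta(-X))$, which is positive for $X\ne0$, so it is a norm. Finally, $\phi(\nu)=\max\{\|z_0\otimes\nu\|,|\ell(z_0\otimes\nu)-\nu_1|\}$, which gives \eqref{eq:bump}.
\end{proof}

So $g$ is biconvex except at the jumps $\pm z_0$, where it has been raised. To show that it remains $BV$-elliptic, we look at competitors along vertical lines.

\begin{defn}\label{def:cal}
A {\it section} consists of values $v_0,\dots,v_K\in Z$, with $K\ge0$, $v_0,v_K\in\{e_\bot,e_\top\}$ and $z_j:=v_j-v_{j-1}\ne0$, together with lengths $l_1,\dots,l_{K-1}>0$ and slopes $\sigma_1,\dots,\sigma_K\in\R$. Its {\it state}, {\it velocity} and {\it defect} are
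$$h:=\sum_{j=1}^{K-1}l_j(v_j)_I,\qquad \xi:=-\sum_{j=1}^K\sigma_jz_j,\qquad \E:=\sum_{j=1}^K\Delta\big(z_j\otimes(-\sigma_j,1)\big).$$
The section is {\it plain} if $K=1$ and $z_1=z_0$. For $W:\R^I\to\R$, we write
$$W'(h;\xi):=\xi_\bot+\liminf_{\tau\downarrow0}\frac{W(h+\tau\xi_I)-W(h)}{\tau}.$$
We call $W$ a {\it calibration on $Z$ with constant $M$} if there is a sublinear function $\Xi:\R^m\to\R$ such that
\begin{itemize}
\item[(C1)] $\xi_\bot+W(h+\xi_I)-W(h)\le\Xi(\xi)$ for all $h\in\R^I$ and $\xi\in\R^m$;
\item[(C2)] $\Xi(z)\le M\Delta(z\otimes(1,0))$ for all $z\in Z-Z$;
\item[(C3)] $W'(h;\xi)\le M\E$ for every section which is not plain.
\end{itemize}
\end{defn}

Condition (C1) implies that $W$ is Lipschitz and that, for all $h$, $\xi$ and $\bar\xi$,
\begin{equation}\label{eq:compare}
W'(h;\xi)\le\Xi(\xi),\qquad W'(h;\xi)\le W'(h;\bar\xi)+\Xi(\xi-\bar\xi).
\end{equation}

\begin{prop}\label{prop:cal}
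If there is a calibration on $Z$ with constant $M$, then the density $g$ associated with $\G$ and $M$ is $BV$-elliptic on $Z$.
\end{prop}

\begin{proof}
{\bf Step 1.} By the stability properties recalled in Section \ref{sec:notation}, it suffices to prove that $\psi$ is $BV$-elliptic. The density $M\Delta(z\otimes\nu)$ is biconvex, lies below $\psi$, and equals $\psi$ for $z\ne\pm z_0$. Thus only flat interfaces with jump $z_0$ need attention.

Let $u_0$ be such an interface, with unit normal $\bar\nu$. Up to adding a constant, its values are $e_\bot$ and $e_\top$. Let $U$ be an open square and let $u\in PC(U;Z)$ satisfy $\{u\ne u_0\}\Subset U$. We extend $u$ by $u_0$ outside $U$. In view of the definition of $\psi(z_0,\cdot)$, it remains to show that
\begin{equation}\label{eq:goal}
F_\psi(u;U)\ge-\bar\nu_1\,\HH^1(J_{u_0}\cap U).
\end{equation}
Let $\pi(x)=x_1$ and $J=J_u\cap U$, and set
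$$\lambda:=\pi_\#(D_1u\res U),\qquad \eta:=\pi_\#\big(\psi([u],\nu_u)\HH^1\res J\big),\qquad h(t):=\int_\R u_I(t,x_2)\,dx_2 .$$
The function $h$ has compact support and bounded variation, with $Dh=\lambda_I$. We choose its right-continuous representative. The measure $\mu:=\lambda_\bot+D(W\circ h)$ has total mass
$$\mu(\R)=D_1u_\bot(U)=D_1(u_0)_\bot(U)=-\bar\nu_1\,\HH^1(J_{u_0}\cap U).$$
Hence \eqref{eq:goal} follows if we prove that $\mu\le\eta$.

\medskip

\noindent{\bf Step 2.} We compare the singular parts. Orient $\nu=\nu_u$ so that $\nu_2\ge0$, and let $f\in L^1(\HH^1\res J)$. By the area formula, the part of $J$ where $\nu_2=0$ projects onto a Lebesgue null set. The part where $\nu_2>0$ contributes to $\pi_\#(f\HH^1\res J)$ an absolutely continuous measure, with density
\begin{equation}\label{eq:area}
t\mapsto\sum_{x\in J\cap\pi^{-1}(t)}\frac{f(x)}{\nu_2(x)}.
\end{equation}
By (C1) and Jensen's inequality, for $a<b$,
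$$\mu((a,b])\le\Xi\big(\lambda((a,b])\big)\le\int_{J\cap\pi^{-1}((a,b])}\Xi(\nu_1[u])\,d\HH^1 .$$
Thus $\mu\le\pi_\#(\Xi(\nu_1[u])\HH^1\res J)$. Where $\nu_2=0$, (C2) gives $\Xi(\nu_1[u])\le\psi([u],\nu)$. Therefore the singular part of $\mu$ is at most that of $\eta$.

\medskip

\noindent{\bf Step 3.} We compare the densities. For almost every $t\in\pi(U)$, the restriction of $u$ to $U\cap\pi^{-1}(t)$ has finitely many jumps. They are located at the points of $J\cap\pi^{-1}(t)$, where $\nu_2>0$, and the one-sided limits are the traces of $u$ (see \cite[Theorem 3.108]{AFP}). With the slopes $\sigma_j=-\nu_1/\nu_2$, this restriction defines a section with state $h(t)$.

Let $\xi$ be its velocity. By \eqref{eq:area}, the densities of $\lambda$ and $\eta$ at $t$ are $\xi$ and $\sum_j\psi(z_j,(-\sigma_j,1))$. For almost every $t$, both $h$ and $W\circ h$ are differentiable at $t$, and $h'(t)=\xi_I$. Since $W$ is Lipschitz, the density of $\mu$ at $t$ is $W'(h(t);\xi)$.

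If the section is plain, then $\xi=-\sigma_1z_0$ and $W'(h(t);\xi)=\sigma_1\le\psi(z_0,(-\sigma_1,1))$. Otherwise, (C3) gives $W'(h(t);\xi)\le M\E\le\sum_j\psi(z_j,(-\sigma_j,1))$. Hence $\mu\le\eta$.
\end{proof}

\section{A four-phase counterexample to the conjecture of Ambrosio and Braides}

We can now state the first main result.

\begin{thm}\label{thm:four}
Let $n\ge2$ and $m\ge4$. There are norms $\varphi_{ij}$ on $\R^n$ such that the energy \eqref{eq:part} is lower semicontinuous with respect to $L^1$ convergence, but its density is not biconvex. The norms can be taken rational crystalline, or smooth away from the origin and uniformly convex.
\end{thm}

\begin{rem}\label{rem:three}
Four phases are needed. Let $m=3$ and let the norms $\varphi_{ij}$ be $BV$-elliptic. Inserting a thin layer of the third phase shows that they satisfy the triangle inequalities. On the matrices whose columns have zero sum, the function
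$$\Phi(X):=\inf\Big\{\sum_{i<j}\varphi_{ij}(\nu_{ij}):\ X=\sum_{i<j}(e_j-e_i)\otimes\nu_{ij}\Big\}$$
is sublinear, and we extend it to $\mathbb M^{3\times n}$ by a linear projection. The decompositions of $(e_2-e_1)\otimes\nu$ are $\nu_{12}=\nu-\zeta$, $\nu_{13}=\zeta$, $\nu_{23}=-\zeta$. Their cost is at least $\varphi_{12}(\nu-\zeta)+\varphi_{12}(\zeta)\ge\varphi_{12}(\nu)$. The other pairs are treated in the same way, so the density is biconvex.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm:four}]
{\bf Step 1.} Let $n=2$, $T=\{0,\dots,m-1\}$, $\bot=0$ and $\top=3$. Let $\G$ consist of the five matrices $G_{ij}:=(e_j-e_i)\otimes(-s_{ij},1)$, where
$$s_{01}=0,\qquad s_{12}=1,\qquad s_{23}=2,\qquad s_{02}=3,\qquad s_{13}=-1 .$$
The linear form $X\mapsto\sum_i i\,X_{i2}$ is positive on $\G$. A direct computation gives
\begin{equation}\label{eq:identity}
2G_{01}+G_{12}+2G_{23}+G_{02}+G_{13}=z_0\otimes(-3,3).
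\end{equation}
Let $g$ be associated with $\G$ and any $M$, and put $\varphi_{ij}=g(e_j-e_i,\cdot)$. By \eqref{eq:cheap}, \eqref{eq:bump} and \eqref{eq:identity},
\begin{multline}\label{eq:violation}
\varphi_{03}(-3,3)\ge3+2\varphi_{01}(0,1)+\varphi_{12}(-1,1)+2\varphi_{23}(-2,1)\\
+\varphi_{02}(-3,1)+\varphi_{13}(1,1).
\end{multline}
A sublinear $\Phi$ is subadditive, so \eqref{eq:identity} and \eqref{eq:violation} exclude biconvexity.

\medskip

\noindent{\bf Step 2.} We estimate $\Delta$ on the jumps $z=e_j-e_i$, $i\ne j$. Call such a jump {\it good} if $0\le i<j\le3$, and {\it bad} otherwise. If $z\otimes\nu\in\C$ with $\nu\ne0$ and $\nu_2\ge0$, then $i,j\le3$, and the linear form of Step 1 gives $(j-i)\nu_2>0$. Hence $z$ is good and $\nu_2>0$. By homogeneity and compactness there are $c,C>0$ such that
\begin{equation}\label{eq:rough}
\Delta(z\otimes(\pm1,0))\ge c,\qquad \Delta(z\otimes(-\sigma,1))\ge
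\begin{cases}
c(1+|\sigma|)&\text{if $z$ is bad},\\
c|\sigma|-C&\text{if $z$ is good}.
\end{cases}
\end{equation}

Now let $z=e_j-e_i$ be good and different from $z_0$, and suppose that $z\otimes(-\sigma,1)=\sum t_{kl}G_{kl}$ with $t_{kl}\ge0$. The second column shows that $t$ is a convex combination of directed paths from $i$ to $j$. For the pairs $01$, $12$ and $23$, the only path is the arc itself. For the pair $02$, we have $t_{01}=t_{12}$, and the first entry in the row of phase $1$ gives $t_{01}(s_{12}-s_{01})=0$. For the pair $13$, we get in the same way $t_{12}=t_{23}=0$. In all cases $\sigma=s_{ij}$. Since $\Delta$ is convex and piecewise linear, we may decrease $c$ so that
\begin{equation}\label{eq:fine}
\Delta\big((e_j-e_i)\otimes(-\sigma,1)\big)\ge c\,|\sigma-s_{ij}|\qquad\text{for these five pairs}.
\end{equation}

\medskip

\noindent{\bf Step 3.} We claim that, for $M$ large,
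$$W(h):=3(h_2-h_1)^+$$
is a calibration on $Z_T$, with $\Xi(\xi)=3|\xi|_1$. Condition (C1) is clear, and (C2) follows from \eqref{eq:rough}.

Consider a section with $k\ge1$ bad jumps. At most three good jumps can be consecutive, so there are at most $3(k+1)\le6k$ of them. By \eqref{eq:compare} and \eqref{eq:rough},
$$W'(h;\xi)\le6\sum_j|\sigma_j|\le C(\E+k)\le C\E ,$$
where $C$ changes from place to place but does not depend on the section.

A section without bad jumps is constant, or plain, or one of the three listed below. There $\bar\xi$ denotes the velocity obtained when all slopes equal the corresponding $s_{ij}$.
$$\begin{array}{c|c|c|c}
\text{phases}&\text{state}&\bar\xi_\bot&(\bar\xi_1,\bar\xi_2)\\ \hline
0,1,3&h_1>0,\ h_2=0&0&(-1,0)\\
0,2,3&h_1=0,\ h_2>0&3&(0,-1)\\
0,1,2,3&h_1>0,\ h_2>0&0&(1,1)
\end{array}$$
In each row $W'(h;\bar\xi)=0$. By \eqref{eq:compare} and \eqref{eq:fine}, $W'(h;\xi)\le3|\xi-\bar\xi|_1\le C\E$. This proves (C3). By Proposition \ref{prop:cal}, the $\varphi_{ij}$ are $BV$-elliptic.

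\medskip

\noindent{\bf Step 4.} Lemma \ref{lem:dim} extends the norms to $\R^n$, and \eqref{eq:violation} persists. To obtain smooth norms, replace $\varphi_{ij}$ by
$$\int_{SO(n)}\varphi_{ij}(R\nu)\,\varrho_\e(R)\,dR+\e|\nu|,$$
where $\varrho_\e$ is a smooth approximation of the identity on $SO(n)$. These norms are smooth away from the origin, uniformly convex and $BV$-elliptic. For small $\e$ they satisfy \eqref{eq:violation} with $2$ in place of the additive constant $3$. We conclude by Theorem \ref{thm:AB}.
\end{proof}

\section{Undecidability of lower semicontinuity}

The second main result concerns partitions with more phases.

\begin{thm}\label{thm:part}
Fix $n\ge2$ and $m\ge2018$. There is no algorithm which, given rational crystalline norms $\varphi_{ij}$ on $\R^n$ for $1\le i<j\le m$, decides whether the energy \eqref{eq:part} is lower semicontinuous with respect to $L^1$ convergence.
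\end{thm}

\begin{rem}
It follows that an algorithmically checkable sufficient condition for lower semicontinuity cannot be necessary, and a checkable necessary condition cannot be sufficient. In particular, no finite list of polynomial inequalities with rational coefficients characterizes it. The proof also gives a statement about provability. If ZFC is consistent, some instance of Post's problem has no solution although ZFC does not prove this. The corresponding crystalline energy is lower semicontinuous, but not provably so in ZFC.
\end{rem}

The same construction applies to functions with arbitrary values in $\R^m$.

\begin{defn}\label{def:hat}
Let $\|\cdot\|$ and $\phi$ be rational crystalline norms on $\Mmn$ and $\R^n$, and let $z_0\in\Z^m\setminus\{0\}$. For $z\in\Z^m$, set $g(z,\nu)=\|z\otimes\nu\|$ if $z\ne\pm z_0$, and $g(\pm z_0,\nu)=\phi(\nu)$. The {\it interpolated density} given by these data is
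$$\hat g(z,\nu):=\int_{[0,1)^m}g(\lfloor z+\omega\rfloor,\nu)\,d\omega,\qquad z\in\R^m,$$
where the integer part is taken componentwise.
\end{defn}

This is the multilinear interpolation of $g$ in the variable $z$, so it is continuous. Since $\int|\lfloor z+\omega\rfloor|_1\,d\omega=|z|_1$, it satisfies $c|z||\nu|\le\hat g(z,\nu)\le C|z||\nu|$.

\begin{thm}\label{thm:jump}
Fix $n\ge2$ and $m\ge2018$. There is no algorithm which, given the data of an interpolated density $\hat g$, decides whether $F_{\hat g}(\cdot;\O)$ is lower semicontinuous on $PC(\O;\R^m)$ along uniformly bounded sequences converging in $L^1$.
\end{thm}

Both theorems are proved by reduction from Post's correspondence problem. Let $\Sigma$ be an alphabet with five letters. An instance consists of two morphisms $\alpha,\beta$ from words over $\Sigma$ to words over $\{1,2\}$. A {\it solution} is a nonempty word $w$ with $\alpha(w)=\beta(w)$. By a theorem of Neary \cite{Neary}, the existence of a solution is undecidable. We use the following standard encoding (compare \cite{Paz,BC}), in which $d:=7$ and $\delta_1,\dots,\delta_d$ is the canonical basis of $\R^d$.

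\begin{lem}\label{lem:post}
From an instance of Post's problem one can compute a rational vector $b\in[-1,1]^d$ and rational $d\times d$ matrices $A_a$, $a\in\Sigma$, with nonnegative entries and column sums at most $1$, such that a word $a_1\dots a_L$ is a solution if and only if
$$b\cdot A_{a_L}\cdots A_{a_1}\delta_1>0 .$$
\end{lem}

\begin{proof}
Let $x_w$ and $y_w$ be the integers whose digits in base $3$ are $\alpha(w)$ and $\beta(w)$. Then $\alpha(w)=\beta(w)$ if and only if $x_w=y_w$. Set $p(\emptyset)=\delta_1$ and, for $w\ne\emptyset$,
$$p(w)=(0,1,x_w,y_w,x_w^2,x_wy_w,y_w^2).$$
We have $x_{wa}=3^{k}x_w+x_a$, where $k$ is the length of $\alpha(a)$, and similarly for $y_{wa}$. Hence $p(wa)=B_ap(w)$ for a matrix $B_a$ with nonnegative integer entries and first column $p(a)$. With $b=\frac12(0,1,0,0,-1,2,-1)$, we get $b\cdot p(\emptyset)=0$ and $2b\cdot p(w)=1-(x_w-y_w)^2$ for $w\ne\emptyset$. It remains to divide all the $B_a$ by their largest column sum.
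\end{proof}

The core of the argument is the next proposition.

\begin{prop}\label{prop:main}
Let $m\ge2018$. There is an integer $M$, depending only on $m$, with the following property. From each instance of Post's problem one can compute a set $\G$ as in Definition \ref{def:g} such that the density $g$ associated with $\G$ and $M$ satisfies:
\begin{itemize}
\item[(i)] if the instance has a solution, then $g$ is not $BV$-elliptic on $Z_T$;
\item[(ii)] if the instance has no solution, then $g$ is $BV$-elliptic on $\Z^m$.
\end{itemize}
\end{prop}

\begin{proof}
{\bf Step 1.} We define $\G$. Take $b$ and $A_a$ from Lemma \ref{lem:post}, and set $c_a:=0\in\R^d$ for $a\in\Sigma$. Add a letter $*$ with $A_*:=0$ and $c_*:=b$. A {\it mode} is a triple
$$q=(r,a,k),\qquad r\in\Z/3\Z,\quad a\in\Sigma\cup\{*\},\quad k\in\{0,\dots,d\},$$
and we call $(r,a)$ its {\it block}. There are $144$ modes.

The phases are $\bot$, $\top$ and the pairs $(q,i)$ with $1\le i\le2d$, which makes $2018$ in all. If $m>2018$, the remaining phases belong to $I$ and appear in no element of $\G$. We call $(q,i)$ a {\it source} phase if $i\le d$, and a {\it target} phase if $i>d$. We agree that $(q,0)=\bot$ and $(q,2d+1)=\top$.

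Each mode has a {\it drift} $\gamma_q\in\R$ and a vector of {\it rates} $\theta_q\in\R^d\times\R^d$, given by
\begin{equation}\label{eq:rates}
\begin{aligned}
\gamma_q&=0,&\theta_q&=(0,\delta_1)&&\text{if }q=(r,a,0),\\
\gamma_q&=c_a\cdot\delta_k,&\theta_q&=(-\delta_k,A_a\delta_k)&&\text{if }q=(r,a,k),\ k\ge1 .
\end{aligned}
\end{equation}
We set $s_q(i):=\gamma_q+\theta_q(1)+\dots+\theta_q(i)$ for $0\le i\le2d$, so that $|s_q(i)|\le2$.

Next we define a directed graph on the phases, the {\it wall graph}. Its arcs are
\begin{align*}
((r,a,k),i)&\to((r,a,k+1),i),&&0\le k<d,\quad 1\le i\le2d,\\
((r,a,d),d+i)&\to((r+1,a',0),i),&&a'\in\Sigma\cup\{*\},\quad 1\le i\le d .
\end{align*}
The set $\G$ consists of the matrices
\begin{align}
&(e_{(q,i+1)}-e_{(q,i)})\otimes(-s_q(i),1),&&q\text{ a mode},\quad 0\le i\le2d,\label{eq:slanted}\\
&(e_{p'}-e_p)\otimes(1,0),&&p\to p'\text{ an arc of the wall graph}.\label{eq:walls}
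\end{align}

Define $\rho,\kappa\in\R^m$ as follows. We put $\rho(q,i)=i$ for $0\le i\le2d+1$. We put $\kappa=k$ on the target phases of the mode $(r,a,k)$, and $\kappa=d+1+k$ on its source phases. All other coordinates are zero. Since $\kappa$ increases along every arc, the wall graph has no directed cycle. The linear form $X\mapsto\kappa\cdot X^1+\Lambda\,\rho\cdot X^2$ is positive on $\G$ for large $\Lambda$, as required.

\medskip

\noindent{\bf Step 2.} We prove (i), for any value of $M$. Let $H:=b\cdot A_{a_L}\cdots A_{a_1}\delta_1>0$. We let a vector of thicknesses $(x,y)\in\R^d_+\times\R^d_+$ evolve from $(0,0)$, with derivative $\theta_q$ while the mode is $q$.

First run the mode $(0,*,0)$ for unit time, which produces $(0,\delta_1)$. Then put $a_{L+1}=*$ and, for $j=1,\dots,L+1$, proceed as follows. The current vector has the form $(0,x)$; relabel it as $(x,0)$. Run the modes $(j,a_j,k)$ for $k=1,\dots,d$, with $j$ taken modulo $3$, each for the time $x_k$. This produces $(0,A_{a_j}x)$. Since $H>0$, we have $x\ne0$ at each stage, so each block lasts a positive time. Modes of zero duration are discarded.

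The process ends at some time $t_*$ with all thicknesses equal to zero. Let $q(t)$ be the mode at time $t$. Set $f_0(t):=\int_0^t\gamma_{q(\tau)}\,d\tau$, so that $f_0(t_*)=H$, and let $f_i(t)$ be $f_0(t)$ plus the sum of the first $i$ thicknesses. While the mode is $q$, we have $f_i'=s_q(i)$.

Let $u_0$ be the flat interface equal to $e_\bot$ below and $e_\top$ above the line through $(0,0)$ and $(t_*,H)$. Define $u:=u_0$ outside the strip $\Pi=(0,t_*)\times\R$, and in $\Pi$ set
$$u(t,x_2):=\begin{cases}
e_\bot&\text{if }x_2<f_0(t),\\
e_{(q(t),i)}&\text{if }f_{i-1}(t)<x_2<f_i(t),\\
e_\top&\text{if }x_2>f_{2d}(t).
\end{cases}$$
This is a compact perturbation of $u_0$ with values in $Z_T$, and it does not jump across $\partial\Pi$.

In the interior of the time interval of a mode, every layer with nonzero rate has positive thickness, and there is at least one such layer. Hence no jump there equals $\pm z_0$. Moreover, an interface which skips some layers only skips layers with zero rate. Its matrix $[u]\otimes\nu_u$ is then a positive multiple of a sum of matrices \eqref{eq:slanted}.

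At a change of mode, each layer of positive thickness keeps its position. Its phase changes from $p$ to some $p'$ which can be reached from $p$ in the wall graph. The corresponding matrix is a sum of matrices \eqref{eq:walls}.

Thus $[u]\ne\pm z_0$ and $[u]\otimes\nu_u\in\C$ on $J_u\cap\Pi$. By \eqref{eq:cheap} and \eqref{eq:bump},
$$F_g(u;\Pi)=\ell(Du(\Pi))=\ell(Du_0(\Pi))=\ell\big(z_0\otimes(-H,t_*)\big)\le F_g(u_0;\Pi)-H .$$
So $g$ is not $BV$-elliptic on $Z_T$.

\medskip

\noindent{\bf Step 3.} From now on the instance has no solution, and $C$ denotes constants depending only on $m$. We construct a calibration on $\Z^m$. Competitors may now take values with negative coordinates, so we have to allow negative thicknesses.

\medskip

{\it Step 3a.} For $y\in\R^d$, let
$$\Gamma(y):=\sup\{b\cdot A_{a_L}\cdots A_{a_1}y:\ L\ge0,\ a_j\in\Sigma\},\qquad V(y):=\Gamma(y^+)-\Gamma(y^-).$$
The function $\Gamma$ is sublinear and $1$-Lipschitz for $|\cdot|_1$, and $\Gamma(\delta_1)\le0$ by Lemma \ref{lem:post}. Hence $V$ is odd and $1$-Lipschitz. By the definition of $\Gamma$,
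\begin{equation}\label{eq:bellman}
c_a\cdot y+V(A_ay)\le V(y)\qquad\text{for all }y\ge0,\ a\in\Sigma\cup\{*\}.
\end{equation}
By oddness, the reverse inequality holds for $y\le0$. Also $\Gamma(y+\tau\delta_1)\le\Gamma(y)$ for all $y$ and all $\tau\ge0$. Increasing $y_1$ either adds a multiple of $\delta_1$ to $y^+$ or removes one from $y^-$. It follows that
\begin{equation}\label{eq:inject}
\tau\mapsto V(y+\tau\delta_1)\quad\text{is nonincreasing, for every }y\in\R^d .
\end{equation}

For $x,y\in\R^d$, let $(x,y)_q\in\R^I$ be the vector with coordinates $x$ on the source phases of $q$, $y$ on its target phases, and $0$ elsewhere. We call such vectors {\it pure}. For $q=(r,a,k)$, define
\begin{equation}\label{eq:W}
W\big((x,y)_q\big):=c_a\cdot x+V(y+A_ax).
\end{equation}
This is consistent, because only the zero vector is pure for two different modes. For each mode, \eqref{eq:W} is a $2$-Lipschitz function of $(x,y)$. By \eqref{eq:rates} and \eqref{eq:inject},
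\begin{equation}\label{eq:flow}
\tau\gamma_q+W\big(((x,y)+\tau\theta_q)_q\big)\le W\big((x,y)_q\big)\qquad\text{for all }x,y\in\R^d,\ \tau\ge0 .
\end{equation}
Indeed, for $k\ge1$ the vector $y+A_ax$ does not change and equality holds.

\medskip

{\it Step 3b.} Let $\K\subset\R^I\subset\R^m$ be the convex cone generated by the vectors $e_{p'}-e_p$, where $p\to p'$ is an arc of the wall graph. We claim that
\begin{equation}\label{eq:mono}
W(h')\le W(h)\qquad\text{if $h$ and $h'$ are pure and }h'-h\in\K .
\end{equation}
Write $h=(x,y)_q$ and $h'=(x',y')_{q'}$, and let $(r,a)$ and $(r',a')$ be the blocks of $q$ and $q'$.

For $\bar r\in\Z/3\Z$ and $1\le i\le d$, define the {\it track} $(\bar r,i)$ to be the set of all target phases $(\cdot,d+i)$ in the blocks $(\bar r-1,\cdot)$ and all source phases $(\cdot,i)$ in the blocks $(\bar r,\cdot)$. Every arc stays in a track. So $h$ and $h'$ have the same sum over each track. A mode has at most one phase in each track. If only one of $q,q'$ has a phase in a given track, the corresponding coordinate therefore vanishes. If they have phases $p$ and $p'$ there, then $h_p=h'_{p'}$. When $p\ne p'$, this common value can be positive only if there is a directed path from $p$ to $p'$, and negative only if there is one from $p'$ to $p$. Finally, the only arcs between different blocks go from a target phase to a source phase, and no arc leads from a source phase to a target phase. There are four cases.
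\begin{itemize}
\item If $r'=r$ and $a'=a$, then $(x',y')=(x,y)$ and $W(h')=W(h)$.
\item If $r'=r$ and $a'\ne a$, there are no such paths, and $h=h'=0$.
\item If $r'=r+1$, then $x=y'=0$ and $x'=y\ge0$. By \eqref{eq:bellman},
$$W(h')=c_{a'}\cdot y+V(A_{a'}y)\le V(y)=W(h).$$
\item If $r'=r-1$, then $x'=y=0$ and $y'=x\le0$. By the reverse of \eqref{eq:bellman},
$$W(h')=V(x)\le c_a\cdot x+V(A_ax)=W(h).$$
\end{itemize}
This proves \eqref{eq:mono}.

For fixed $q$ and $q'$, the pairs $(h,h')$ in \eqref{eq:mono} form a polyhedral cone which does not depend on the instance. By Lemma \ref{lem:hoffman}, any pair of pure vectors of these modes is within distance $C\dist(h'-h,\K)$ of that cone. By the Lipschitz bound, there is $C_0=C_0(m)\ge1$ such that
\begin{equation}\label{eq:order}
W(h')-W(h)\le C_0\dist(h'-h,\K)
\end{equation}
for all pure $h,h'$. We extend $W$ to $\R^I$ by
$$W(h):=\inf\{W(\bar h)+C_0\dist(h-\bar h,\K):\ \bar h\text{ pure}\}.$$
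Since $\dist(\cdot,\K)$ is subadditive, this function is finite, agrees with \eqref{eq:W} on pure vectors, and satisfies \eqref{eq:order} for all $h,h'\in\R^I$. As $\dist(\xi,\K)=|\xi_\bot|+|\xi_\top|+\dist(\xi_I,\K)$, condition (C1) holds with
$$\Xi(\xi):=C_0\dist(\xi,\K).$$

\medskip

\noindent{\bf Step 4.} We verify (C2) and (C3). For a family of numbers $f=(f(q,i))$ indexed by the matrices \eqref{eq:slanted}, put
$$Bf:=\sum_{q,i}f(q,i)\,(e_{(q,i+1)}-e_{(q,i)}),\qquad Sf:=-\sum_{q,i}s_q(i)f(q,i)\,(e_{(q,i+1)}-e_{(q,i)}).$$
The map $B$ does not depend on the instance. We have $|Sf|_1\le4|f|_1$, and $\rho\cdot Bf=|f|_1$ if $f\ge0$. The elements of $\C$ are the matrices with first column in $Sf+\K$ and second column $Bf$, for some $f\ge0$. Hence, for every matrix $X$, there is $f\ge0$ with
\begin{equation}\label{eq:near}
\dist(X^1-Sf,\K)+|X^2-Bf|_1=\Delta(X).
\end{equation}
For $X=z\otimes(1,0)$, this gives $|f|_1\le C\Delta(X)$, and then $\Xi(z)\le C\Delta(X)$. So (C2) holds if $M\ge C$.

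Now take a section which is not plain. Let $f_j$ be given by \eqref{eq:near} for $X=z_j\otimes(-\sigma_j,1)$, and let $f:=\sum_jf_j$. We have $\sum_jz_j=\iota z_0$ with $\iota\in\{-1,0,1\}$. Summing \eqref{eq:near}, we obtain
\begin{equation}\label{eq:sum}
\dist(\xi-Sf,\K)\le\E,\qquad \sum_j|z_j-Bf_j|_1\le\E,\qquad |f|_1=\rho\cdot Bf\le C(\iota^++\E).
\end{equation}
In particular, by \eqref{eq:compare},
\begin{equation}\label{eq:crude}
W'(h;\xi)\le\Xi(\xi)\le C(\iota^++\E).
\end{equation}

If $\E\le1$, then \eqref{eq:sum} gives $|z_j|_1\le C$ for all $j$. The cone $\mathcal B:=\{Bf':f'\ge0\}$ is closed, and only finitely many integer vectors satisfy this bound. So there is $\e_0=\e_0(m)\in(0,1)$ such that $\E<\e_0$ forces $z_j\in\mathcal B$ for all $j$. If $\iota\le0$ or $\E\ge\e_0$, then \eqref{eq:crude} already gives $W'(h;\xi)\le C\E$. We may thus assume that $\iota=1$ and that all $z_j$ lie in $\mathcal B$.

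By Lemma \ref{lem:hoffman}, there are $\bar f_j\ge0$ with $B\bar f_j=z_j$ and $\sum_j|\bar f_j-f_j|_1\le C\E$. Their sum $\bar f$ satisfies $B\bar f=z_0$. Hence $\bar f(q,i)=\lambda_q$ is independent of $i$, with $\lambda_q\ge0$ and $\sum_q\lambda_q=1$.

Suppose that $(z_j)_I=0$ for all $j$. Being a nonzero integer vector of $\mathcal B$, each $z_j$ is then a positive integer multiple of $z_0$. Since $\sum_jz_j=z_0$, the section would be plain. Therefore some $z_j$ has a nonzero coordinate at a phase $(q,i)\in I$. This coordinate is an integer, so
$$1\le|\bar f_j(q,i-1)-\bar f_j(q,i)|\le\lambda_q .$$
It follows that $\lambda_q=1$, and all the $\bar f_j$ are supported on this single mode $q$. Consequently the state $h$ is pure of mode $q$, and $\bar\xi:=S\bar f$ satisfies $\bar\xi_\bot=\gamma_q$ and $\bar\xi_I=(\theta_q)_q$. By \eqref{eq:flow}, $W'(h;\bar\xi)\le0$. By \eqref{eq:compare} and \eqref{eq:sum},
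$$W'(h;\xi)\le\Xi(\xi-\bar\xi)\le C_0\big(\dist(\xi-Sf,\K)+4|f-\bar f|_1\big)\le C\E .$$
Thus (C3) holds once $M$ exceeds a constant depending only on $m$. Proposition \ref{prop:cal} yields (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:part}]
Fix the integer $M$ of Proposition \ref{prop:main}. Given an instance of Post's problem, compute $\G$ and the associated density $g$, and replace $g$ by $g^{(n)}$ if $n\ge3$. By Lemma \ref{lem:g}, the $\varphi_{ij}:=g(e_j-e_i,\cdot)$ are rational crystalline norms which can be computed from the instance. Since $Z_T\subset\Z^m$, Proposition \ref{prop:main}, Lemma \ref{lem:dim} and Theorem \ref{thm:AB} show that \eqref{eq:part} is lower semicontinuous if and only if the instance has no solution. An algorithm for lower semicontinuity would therefore decide Post's problem with five pairs of words, contradicting \cite{Neary}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:jump}]
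The density $g$ of the previous proof has the form required in Definition \ref{def:hat}, with computable data. If the instance has a solution, then $F_{\hat g}$ is not lower semicontinuous on $PC(\O;Z_T)$, where it coincides with $F_g$.

Suppose that there is no solution, so that $g$ is $BV$-elliptic on $\Z^m$. For $a,a'\in\R^m$, the map $\omega\mapsto\lfloor a'+\omega\rfloor-\lfloor a+\omega\rfloor$ is $\Z^m$-periodic. Shifting $\omega$ by $-a$ and using Fubini's theorem, we get
$$F_{\hat g}(u;\O)=\int_{[0,1)^m}F_g(\lfloor u+\omega\rfloor;\O)\,d\omega\qquad\text{for all }u\in PC(\O;\R^m).$$
Let $u_k\to u$ in $L^1$, with $u_k,u\in PC(\O;\R^m)$ uniformly bounded. For almost every $\omega$, none of the finitely many values of $u+\omega$ has an integer coordinate. For such $\omega$, we have $\lfloor u_k+\omega\rfloor\to\lfloor u+\omega\rfloor$ in $L^1$, and all these functions take values in one finite subset of $\Z^m$. By Theorem \ref{thm:AB} and Fatou's lemma,
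$$F_{\hat g}(u;\O)\le\liminf_{k\to\infty}F_{\hat g}(u_k;\O).$$
So lower semicontinuity is again equivalent to the absence of a solution.
\end{proof}

\section{Concluding remarks and open problems}

Theorems \ref{thm:part} and \ref{thm:jump} concern the exact question of lower semicontinuity. The gain $H/t_*$ per unit length obtained in Step 2 of the proof of Proposition \ref{prop:main} is very small when the solution of Post's problem is long. Our argument therefore does not exclude that the relaxed density can be computed to any prescribed accuracy, and we leave this question open.

\medskip

The number $2018$ has not been optimized. With three phases, lower semicontinuity is decided by the triangle inequalities (Remark \ref{rem:three}). With four, Theorem \ref{thm:four} shows that convexity is no longer the right criterion. We do not know whether the four-phase problem is decidable.

\medskip

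The approximation theorem of \cite{BI} has a counterpart in $BD$, with piecewise rigid motions in place of piecewise constant functions. The corresponding notions are $BD$-ellipticity and symmetric joint convexity \cite{FPS}. Our calibrations do not apply directly, because the jump of a piecewise rigid motion varies along an interface. It is natural to ask whether $BD$-ellipticity is undecidable as well. The same question can be asked for the quasiconvexity of bulk densities given by finite data.

\end{document}
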